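\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{lem}[Theo]{Lemma}
\newtheorem{prop}[Theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[Theo]{Definition}
\theoremstyle{remark}
\newtheorem{Rema}[Theo]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of the Beale-Kato-Majda criterion]
{On the failure of the Beale-Kato-Majda criterion in critical Besov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Beale-Kato-Majda criterion is false for the three-dimensional Euler equations, and hence for the Euler-Boussinesq system, in every critical Besov space $B^{1+3/p}_{p,1}(\RR^3)$, $1\le p\le\infty$. We construct one initial velocity, lying in all these spaces, whose solution blows up in finite time while its vorticity stays continuous and arbitrarily small and its $H^{5/2}$ norm stays bounded. We also find the exact amount of extra regularity that restores the criterion. For a concave weight $\phi$, the criterion holds for the data with $\sum_q e^{\phi(q)}\|\Delta_q\omega^0\|_{L^\infty}<\infty$ if and only if $\int_1^\infty\phi(s)s^{-2}ds=\infty$.
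\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{A}

We study the continuation of strong solutions of the Euler-Boussinesq system
\begin{equation}\label{EB}
\left\{\begin{array}{l}
\partial_t v+v\cdot\nabla v+\nabla\Pi=\rho\,e_3,\qquad (t,x)\in\RR_+\times\RR^3,\\
\partial_t\rho+v\cdot\nabla\rho-\kappa\Delta\rho=0,\\
\Div v=0,\qquad (v,\rho)_{|t=0}=(v^0,\rho^0).
\end{array}\right.
\end{equation}
The unknowns are the velocity $v$, the density $\rho$ and the pressure $\Pi$, and $\kappa\ge0$ is a constant. When $\rho^0=0$ the density remains zero and we are left with the incompressible Euler equations
\begin{equation}\label{E}
\partial_t v+v\cdot\nabla v+\nabla\Pi=0,\qquad \Div v=0,\qquad v_{|t=0}=v^0 ,
\end{equation}
whose vorticity $\omega=\curl v$ obeys
\begin{equation}\label{vort}
\partial_t\omega+v\cdot\nabla\omega=\omega\cdot\nabla v .
\end{equation}
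A continuation criterion for \eqref{EB} must therefore be true for \eqref{E} in the first place.

The system \eqref{E} is locally well-posed in the critical Besov spaces
$$B^4_{1,1}\hookrightarrow B^{1+\frac3p}_{p,1}\hookrightarrow B^1_{\infty,1},\qquad 1\le p\le\infty;$$
see Chae \cite{chae}, Zhou \cite{zhou}, Pak and Park \cite{pp} and \cite[Chapter 7]{bcd}. For $v^0\in L^2\cap B^1_{\infty,1}$ we denote by $T^*$ the lifespan of the solution in this space.

\begin{defi}
We say that the \emph{Beale-Kato-Majda (BKM) criterion holds} in a space $\mathcal X$ if, for every divergence-free $v^0\in\mathcal X\cap L^2\cap B^1_{\infty,1}$,
$$T^*<\infty\quad\Longrightarrow\quad\int_0^{T^*}\|\omega(t)\|_{L^\infty}\,dt=\infty .$$
\end{defi}

Beale, Kato and Majda \cite{bkm} proved this in $H^s$ for integers $s\ge3$. It is also true for all $s>\frac52$ and in $C^{1,\alpha}$, $\alpha>0$ (see \cite{bcd,che}), and for such data the $L^\infty$ norm can be weakened \cite{kot}. The proofs use a logarithmic interpolation inequality which is not available at critical regularity. There the known criterion involves the stronger norm $\|\omega\|_{B^0_{\infty,1}}$, see \cite{chae}.

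This gap has shaped the global theory in critical spaces. In the plane $\|\omega\|_{L^\infty}$ is conserved, yet global existence needed a new estimate, due to Vishik \cite{vis} and, for $p=\infty$, to Hmidi and Keraani \cite{hk}. For axisymmetric flows without swirl, Abidi, Hmidi and Keraani \cite{ahk} passed from a bound on $\|\omega\|_{L^\infty}$ to a Lipschitz bound through a decomposition of the vorticity adapted to this geometry. Sulaiman \cite{sul} did the same for \eqref{EB} with $\kappa>0$, bringing the theorem of Hmidi and Rousset \cite{hr} down to $v^0\in B^{5/2}_{2,1}$. Both \cite{ahk} and \cite{sul} record as open whether the BKM criterion is valid in these spaces, and the same obstacle appears in the recent work of Danchin and Jeong \cite{dj}.

Singular solutions of \eqref{E} are now known. Elgindi \cite{elg} constructed them in $C^{1,\alpha}$ for small $\alpha$, and C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{cmz} gave a multiscale construction. Axisymmetric examples without swirl exist for all $\alpha<\frac13$ \cite{bc,chen,swzz,shk}. Blow-up from smooth data has been announced by OpenAI (see the account in \cite{bc}) and in \cite{abc,zheng}. All these data lie in spaces where the criterion holds, so their vorticity becomes unbounded and they leave the question open. Our first result answers it in the negative, for all $p$ at once.

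\begin{Theo}\label{T1}
For every $\varepsilon>0$ there is a divergence-free vector field $v^0\in B^4_{1,1}(\RR^3)$, smooth outside the origin, whose solution of \eqref{E} has lifespan $T^*=1$ and satisfies
$$\int_0^1\|\nabla v(t)\|_{L^\infty}dt=\infty,\qquad \sup_{0\le t<1}\|\omega(t)\|_{L^\infty}\le\varepsilon .$$
Moreover $\omega$ extends continuously to $[0,1]\times\RR^3$, and $v$ extends to an element of $\mathcal C([0,1];B^{5/2}_{2,r})$ for every $r>1$. In particular, the BKM criterion fails in $B^{1+3/p}_{p,1}$ for every $p\in[1,\infty]$.
\end{Theo}

The criterion thus breaks down somewhere between $C^{1,\alpha}$ and $B^1_{\infty,1}$. To locate the transition, we call \emph{weight} a concave nondecreasing Lipschitz function $\phi$ on $\RR_+$ with $\phi(0)=0$. We put $\phi(-1)=0$ and
$$\|\omega\|_\phi:=\sum_{q\ge-1}e^{\phi(q)}\|\Delta_q\omega\|_{L^\infty},\qquad
\mathcal B^\phi:=\big\{v\in L^2:\ \Div v=0,\ \|\curl v\|_\phi<\infty\big\},$$
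where the $\Delta_q$ are the Littlewood-Paley blocks. The weight $\phi=0$ gives the critical space $L^2\cap B^1_{\infty,1}$, and linear weights give H\"older regularity.

\begin{Theo}\label{T2}
Let $\phi$ be a weight. The BKM criterion holds in $\mathcal B^\phi$ if and only if
\begin{equation}\label{osg}
\int_1^\infty\frac{\phi(s)}{s^2}\,ds=\infty .
\end{equation}
If the integral is finite, then for every $\varepsilon>0$ there is $v^0\in\mathcal B^\phi$ with $T^*=1$ and $\int_0^1\|\omega(t)\|_{L^\infty}dt\le\varepsilon$.
\end{Theo}

\begin{Rema}
The pair $(v^0,0)$ given by Theorem \ref{T1} has the regularity required in \cite{sul}, and $(v,0)$ solves \eqref{EB} for every $\kappa\ge0$. So the step from bounded vorticity to Lipschitz velocity in \cite{ahk,sul} is false without the symmetry assumption.
\end{Rema}

\begin{Rema}
For $\phi(s)\sim s(\log s)^{-\gamma}$ the criterion holds exactly when $\gamma\le1$. It can thus fail for an initial vorticity with modulus of continuity $h^{1/(\log\log(1/h))^{2}}$, which is very close to a H\"older modulus. We do not determine the corresponding threshold in weighted spaces built on $L^p$ with $p<\infty$.
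\end{Rema}

Let us describe the proofs. We work with flows that are symmetric with respect to the three coordinate planes. Near the origin such a flow is a diagonal strain, which stretches the axes by factors $\lambda_1(t),\lambda_2(t),\lambda_3(t)$. Vorticity inserted at a much smaller scale and directed along $e_i$ is amplified by $\lambda_i$, and it creates an additional strain in the plane orthogonal to $e_i$. We use this as a control on the path $(\log\lambda_1,\log\lambda_2,\log\lambda_3)$, and we send the path to infinity by perturbations of the data whose norms are summable. The strains created at different scales add up at the origin, whereas the sizes of the vorticities do not.

For Theorem \ref{T2} we insert almost planar layers, directed alternately along $e_1$ and $e_2$. They are too costly in $B^4_{1,1}$. For Theorem \ref{T1} we use vortex tubes, which are efficient only at the times when two of the $\lambda_l$ are small. A tube cannot increase the factor $\lambda_i$ that amplifies it. We therefore keep two time windows with different stretching directions. Acting first on the later window and then, at smaller scales, on the earlier one, we create two new windows which are much stronger.

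Several ingredients come from earlier work. The accumulation of hyperbolic strain over many scales goes back to Bahouri and Chemin \cite{bach}, and it drives the ill-posedness results of Bourgain and Li \cite{bl} and of Elgindi and Jeong \cite{ej}. Jeong and Yoneda \cite{jy} used a smoothed Bahouri-Chemin flow to stretch a smaller vortex. The reduction to the strain at the origin is central in \cite{elg,cmz,bc}, and the passage through a sequence of exact solutions is also a feature of the smooth-data construction described in \cite{bc}. Planar flows varying slowly in the third variable were used by Chemin and Gallagher \cite{cg}. The sufficiency of \eqref{osg} is the argument of \cite{bkm} combined with Osgood's lemma.

Section \ref{B} contains the notation and the facts on the Euler equations that we need. In Section \ref{C} we show how to modify the strain of a symmetric flow. The two theorems are proved in Section \ref{D}.

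\section{Preliminaries}\label{B}

\subsection{Notation}
\begin{itemize}
\item The letters $c,C$ denote positive absolute constants. The constants hidden in $\lesssim$ and $O(\cdot)$ are absolute too.
\item $\PP$ is the Leray projector, and $V(t):=\int_0^t\|\nabla v(t')\|_{L^\infty}dt'$.
\item $(i,j,k)$ is a permutation of $(1,2,3)$, and $E_{jk}:=e_j\otimes e_j-e_k\otimes e_k$.
\item $\theta$ is a fixed smooth even function, nonincreasing on $\RR_+$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
\end{itemize}

\subsection{Littlewood-Paley decomposition and Besov spaces}
We use the inhomogeneous dyadic blocks $(\Delta_q)_{q\ge-1}$ of \cite[Chapter 2]{bcd}. The norm of $f$ in $B^s_{p,r}$ is the $\ell^r$ norm of $(2^{qs}\|\Delta_qf\|_{L^p})_q$, and $B^s_{2,2}=H^s$. The homogeneous norm $\dot B^4_{1,1}$ is invariant, up to a constant, under $f\mapsto\delta f(\cdot/\delta)$, and $\PP$ is bounded for this norm. If $\Div v=0$ and $q\ge0$, then $\|\Delta_q\nabla v\|_{L^\infty}\lesssim\|\Delta_q\omega\|_{L^\infty}$.

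\subsection{About the Euler equations}
The following statement is classical, see \cite[Chapter 7]{bcd} and \cite{chae,pp}.

\begin{prop}\label{local}
A divergence-free $v^0\in L^2\cap B^1_{\infty,1}$ generates a unique maximal solution $v\in\mathcal C([0,T^*);L^2\cap B^1_{\infty,1})$ of \eqref{E}, and its energy is conserved. If $T^*<\infty$, then $V(T^*)=\infty$. If $v^0$ also belongs to $B^{1+3/p}_{p,1}$, or to $H^m$ with $m\ge3$, this regularity persists on $[0,T^*)$.
\end{prop}

We recall the energy estimates for two solutions $v,\tilde v$ (see \cite[Chapter 3]{mb}):
\begin{equation}\label{energy}
\begin{split}
\|(\tilde v-v)(t)\|_{L^2}&\le e^{V(t)}\|\tilde v^0-v^0\|_{L^2},\\
\|\nabla^{10}v(t)\|_{L^2}&\le e^{CV(t)}\|\nabla^{10}v^0\|_{L^2}.
\end{split}
\end{equation}
The norms $\|\cdot\|_\phi$ are propagated in the same way. Concavity is not needed here.

\begin{lem}\label{weight}
Let $\phi$ be nondecreasing and $\frac12$-Lipschitz, with $\phi(0)=0$. Then $\|\omega(t)\|_\phi\le e^{CV(t)}\|\omega^0\|_\phi$ on $[0,T^*)$.
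\end{lem}

\begin{proof}
Put $\omega_l=\Delta_l\omega$, $d_l=\|\omega_l\|_{L^\infty}$ and $\bar v_l=\sum_{|l'-l|\le3}\Delta_{l'}v$. We claim that
\begin{equation}\label{comm}
\|[\Delta_q,v\cdot\nabla]\omega\|_{L^\infty}+\|\Delta_q(\omega\cdot\nabla v)\|_{L^\infty}\lesssim\|\nabla v\|_{L^\infty}\sum_l2^{-|l-q|}d_l .
\end{equation}
If $l\ge q+5$, the contributions of $\omega_l$ to the two terms have the form $\Delta_q\Div$ of a product of $\omega_l$ and $\bar v_l$, so they are $O(2^{q-l}\|\nabla v\|_{L^\infty}d_l)$. If $l\le q+4$, writing $\Delta_q$ as a convolution bounds $[\Delta_q,v\cdot\nabla]\omega_l$ by $C2^{l-q}\|\nabla v\|_{L^\infty}d_l$. In the stretching term, the indices $|l-q|\le4$ are handled by H\"older's inequality. In the sum over $l\le q-5$ we may replace $v$ by $\bar v_q$, which gives the bound $C\|\omega\|_{L^\infty}\sum_{|l-q|\le3}d_l$. This proves \eqref{comm}.

Now apply $\Delta_q$ to \eqref{vort} and use the maximum principle and \eqref{comm}. Multiply by $\min(e^{\phi(q)},R)$ and sum over $q$. Since $e^{1/2}<2$, Gronwall's lemma applies with a constant independent of $R$, and we let $R\to\infty$.
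\end{proof}

The next lemma reduces blow-up to the construction of a sequence of smooth solutions.

\begin{lem}\label{limit}
Let $(v_n)$ be solutions of \eqref{E} in $\mathcal C([0,1];H^{10})$ such that
$$\sum_n\|v^0_{n+1}-v^0_n\|_{L^2\cap B^1_{\infty,1}}<\infty,\qquad V_n(1):=\int_0^1\|\nabla v_n\|_{L^\infty}dt\longrightarrow\infty .$$
Then the solution $v$ with datum $\lim v^0_n$ has lifespan $T^*\le1$, and $v_n(t)\to v(t)$ in $L^2$ for $t<T^*$.
\end{lem}

\begin{proof}
By \eqref{energy}, $v_n\to v$ in $L^\infty([0,T];L^2)$ whenever $T\le1$ and $T<T^*$. The sequence $\beta_q=\sup_n\|\Delta_q\omega_n^0\|_{L^\infty}$ is summable. Hence there is an unbounded $\phi$ as in Lemma \ref{weight} with $\beta:=\sum e^{\phi(q)}\beta_q<\infty$. Suppose that $T^*>1$. As long as $V_n(t)\le V(1)+1$, Bernstein's inequality and Lemma \ref{weight} give, for every $J\ge0$,
$$\|\nabla(v_n-v)(t)\|_{L^\infty}\lesssim2^{\frac52J}\|(v_n-v)(t)\|_{L^2}+e^{-\phi(J)}\beta e^{C(V(1)+1)} .$$
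Choosing $J$ and then $n$ large, we make the left side smaller than $\frac12$. By continuity, $V_n(1)\le V(1)+1$ for all large $n$, a contradiction.
\end{proof}

\section{Study of the strain of symmetric flows}\label{C}

\begin{defi}
A vector field $v$ is \emph{symmetric} if $v(\mathcal Rx)=\mathcal Rv(x)$ for the reflections $\mathcal R$ in the three coordinate planes. An \emph{admissible flow} is a symmetric solution of \eqref{E} that belongs to $\mathcal C([0,1];H^m)$ for every $m$.
\end{defi}

Symmetry is preserved by \eqref{E}, by uniqueness. An admissible flow vanishes at the origin and its gradient there is diagonal. We write
$$A(t)=\nabla v(t,0)=\diag(a_1,a_2,a_3),\qquad \ell_l(t)=\int_0^ta_l\,dt',\qquad\lambda_l=e^{\ell_l},$$
and $F=\diag(\lambda_1,\lambda_2,\lambda_3)$. Incompressibility gives $\ell_1+\ell_2+\ell_3=0$. A tilde or an upper index on $v$ is carried over to these quantities. We also set
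$$\nu_i(t)=\lambda_i(t)\Big/\int_0^1\lambda_i\,dt' .$$
Suppose that $|a_i|\le M$ with $M\ge1$. Then $\ell_i\ge\max\ell_i-\frac12$ on an interval of length $\frac1{2M}$, and therefore
\begin{equation}\label{nu}
\nu_i(t)\le4M\exp\big(\ell_i(t)-\max_{[0,1]}\ell_i\big).
\end{equation}

\subsection{Insertion of a small scale}
Let $v$ be admissible and $0<\delta\le1$. Let $U$ be a symmetric divergence-free field, lying in $\mathcal C^1([0,1];H^m)$ for every $m$, for which the quantities below are finite. The time norms are taken over $[0,1]$:
\begin{align*}
\mathcal E&=\PP\big(\partial_tU+Ax\cdot\nabla U+AU+U\cdot\nabla U\big),\\
P&=\|\mathcal E\|_{L^\infty L^2}+\delta\|v^0\|_{H^{10}}\big\||x||U|+|x|^2|\nabla U|\big\|_{L^\infty L^2},\\
Q&=\|\nabla^{10}U\|_{L^\infty L^2}+\delta\|v^0\|_{H^{10}},\\
\Lambda&=1+V(1)+\|\nabla U\|_{L^1L^\infty}.
\end{align*}

\begin{prop}\label{insert}
There is an absolute constant $C_*$ with the following property. If $e^{C_*\Lambda}P^{3/4}Q^{1/4}\le\frac12$, then the datum $v^0+\delta U(0,\cdot/\delta)$ generates an admissible flow
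$$\tilde v(t,x)=v(t,x)+\delta\,(U+u)(t,x/\delta),$$
and on $[0,1]$
$$\|u\|_{L^2}\le e^{C_*\Lambda}P,\quad\|\nabla^{10}u\|_{L^2}\le e^{C_*\Lambda}Q,\quad\|\nabla u\|_{L^\infty}\le e^{C_*\Lambda}P^{\frac34}Q^{\frac14}.$$
\end{prop}

\begin{proof}
The fields $v_\delta(t,x)=\delta^{-1}v(t,\delta x)$ and $\tilde v_\delta=v_\delta+U+u$ solve \eqref{E}, and $u(0)=0$. With $\bar v=v_\delta-Ax$ we have
$$\PP\big(\partial_tu+\tilde v_\delta\cdot\nabla u+u\cdot\nabla(v_\delta+U)\big)=-\mathcal E-\PP(\bar v\cdot\nabla U+U\cdot\nabla\bar v).$$
Taylor's formula and \eqref{energy} give
$$|\bar v|+|x||\nabla\bar v|\lesssim\delta|x|^2\|\nabla^2v\|_{L^\infty}\le e^{C\Lambda}\delta|x|^2\|v^0\|_{H^{10}}.$$
So the $L^2$ estimate yields $\|u\|_{L^2}\le e^{C\Lambda}P$. As long as $\|\nabla u\|_{L^\infty}\le1$, the time integral of $\|\nabla\tilde v_\delta\|_{L^\infty}$ is at most $\Lambda$. We apply \eqref{energy} to $\tilde v_\delta$ and to $v_\delta$. Since $\|\nabla^{10}v_\delta(0)\|_{L^2}=\delta^{15/2}\|\nabla^{10}v^0\|_{L^2}$, we get $\|\nabla^{10}u\|_{L^2}\le e^{C\Lambda}Q$. The inequality
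$$\|\nabla u\|_{L^\infty}\lesssim\|u\|_{L^2}^{3/4}\|\nabla^{10}u\|_{L^2}^{1/4}$$
now gives the third bound, hence $\|\nabla u\|_{L^\infty}\le\frac12$. By continuity and Proposition \ref{local}, the solution and the bounds extend to $[0,1]$.
\end{proof}

\subsection{Planar layers}
Our first tool adds a prescribed amount $D$ of deformation in the plane $(x_j,x_k)$. It uses a vorticity spread over about $J$ dyadic scales.

\begin{prop}\label{layer}
There is an absolute constant $C_0\ge1$ with the following property. Let $v$ be admissible, let $D\ge1$, and let $J$ satisfy
$$J\ge C_0\big(D+V(1)\big),\qquad\|v^0\|_{H^{10}}\le e^J .$$
For any $(i,j,k)$ there are an admissible flow $\tilde v$ and a continuous function $\mu$ with
$$0\le\mu\le C_0D\nu_i,\qquad\int_0^1\mu\,dt=D,$$
such that on $[0,1]$
\begin{align}
|\tilde A-A-\mu E_{jk}|&\le e^{-J},\label{L1}\\
\|\nabla(\tilde v-v)\|_{L^\infty}&\le C_0D\nu_i+e^{-J},\label{L2}\\
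\|\tilde\omega-\omega\|_{L^\infty}&\le C_0DJ^{-1}\nu_i+e^{-J}.\label{L3}
\end{align}
Moreover $\tilde v^0-v^0\in B^4_{1,1}$, $\|\tilde v^0-v^0\|_{L^2}\le e^{-J}$ and $\|\tilde v^0-v^0\|_{H^{10}}\le e^{C_0J}$.
\end{prop}

\begin{proof}
\emph{Step 1: a planar flow.} Put $y=(y_1,y_2)=(x_j,x_k)$ and $\bar A=\diag(a_j,a_k)$. Let $h$ be smooth, odd and supported in $[-2,2]$, with $0\le h\le1$ on $\RR_+$, $h=1$ on $[e^{-J},1]$ and $|h^{(m)}|\le C_me^{mJ}$. Let $\zeta_*=D\nu_i(0)/(c_1J)$, where $c_1$ is the absolute constant in \eqref{low} below. For $0\le\zeta\le\zeta_*$ consider
$$\partial_t\xi+(\bar Ay+W)\cdot\nabla\xi=0,\qquad\xi_{|t=0}=h(y_1)h(y_2),$$
$$W=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi),\qquad\psi=\zeta\lambda_i\Delta^{-1}\xi .$$
Since $a_j+a_k=-a_i$, this is the vorticity form of
\begin{equation}\label{2D}
\partial_tW+(\bar Ay+W)\cdot\nabla W+\bar AW+\nabla\Pi=0,\qquad\Div W=0 .
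\end{equation}
As for the planar Euler equations \cite[Chapter 4]{mb}, there is a unique solution, which is smooth in $(y,\zeta)$ and continues as long as $\nabla W\in L^1L^\infty$. The function $\xi$ has compact support and is odd in $y_1$ and in $y_2$.

As long as
\begin{equation}\label{boot}
\int_0^t\big(|A|+\|\nabla W\|_{L^\infty}\big)dt'\le J/4,
\end{equation}
we have $|\xi|\le1$ and $|\nabla\xi|\lesssim e^{2J}$, and $\xi$ is supported in $\{|y|\le e^J\}$. Splitting the singular integral at the radius $e^{-2J}$ gives $\|\nabla^2\Delta^{-1}\xi\|_{L^\infty}\lesssim J$. Hence
\begin{equation}\label{up}
\|\nabla W\|_{L^\infty}\lesssim J\zeta\lambda_i\lesssim D\nu_i,\qquad\|\curl W\|_{L^\infty}\le\zeta\lambda_i\lesssim DJ^{-1}\nu_i .
\end{equation}
The integral in \eqref{boot} is then at most $V(1)+CD$, which is less than $J/4$ if $C_0$ is large. So \eqref{boot} and \eqref{up} hold on $[0,1]$.

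By symmetry $|W_l|\le\|\nabla W\|_{L^\infty}|y_l|$ for $l=1,2$. Along a trajectory each coordinate thus keeps its sign and changes by a factor at most $e^{J/4}$. Consequently $\xi\ge0$ on $\RR_+^2$ and $\xi=1$ on $[e^{-3J/4},e^{-J/4}]^2$. The Biot-Savart law gives
\begin{equation}\label{low}
\partial_1W_1(t,0)=\frac{4\zeta\lambda_i}{\pi}\int_{\RR_+^2}\frac{y_1y_2}{|y|^4}\,\xi\,dy\ge c_1J\zeta\lambda_i .
\end{equation}
The time integral of the left side vanishes for $\zeta=0$ and is at least $D$ for $\zeta=\zeta_*$. We fix $\zeta_0$ for which it equals $D$, and we set $\mu(t)=\partial_1W_1(t,0;\zeta_0)$.

\emph{Step 2: higher derivatives.} By \eqref{boot} and the usual tame energy estimate for \eqref{2D}, $\|W\|_{H^m}\le e^{C_mJ}$. For $n\ge1$, the field $W^{[n]}=\partial_\zeta^nW$ solves, up to a gradient,
\begin{multline*}
\partial_tW^{[n]}+(\bar Ay+W)\cdot\nabla W^{[n]}+W^{[n]}\cdot\nabla W+\bar AW^{[n]}\\
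=-\sum_{0<l<n}\binom nlW^{[l]}\cdot\nabla W^{[n-l]}.
\end{multline*}
In the estimate of $\|\nabla^mW^{[n]}\|_{L^2}$, this norm is multiplied by $C_m(|A|+\|\nabla W\|_{L^\infty})$. The other terms involve only $\|W^{[n]}\|_{H^{m-1}}$ (when $m\ge1$) and Sobolev norms of $W^{[l]}$ with $l<n$. Induction on $n$, and then on $m$, gives $\|W^{[n]}\|_{H^m}\le e^{C_{n,m}J}$.

The function $\curl W^{[n]}$ is odd in both variables and supported in $\{|y|\le e^J\}$, so its moments of order $0$ and $1$ vanish. It follows that
\begin{equation}\label{decay}
|\partial_\zeta^n\nabla^m\psi|\le e^{C_{n,m}J}(1+|y|)^{-2-m}.
\end{equation}
The pressure is $\Pi=(-\Delta)^{-1}\big(2\Div(\bar A\nabla^\perp\psi)+\Div\Div(W\otimes W)\big)$, and $|A|\le e^{CJ}$ by \eqref{energy}. Thus $\|\partial_\zeta\Pi\|_{L^2(\RR^2)}\le e^{CJ}$.

\emph{Step 3: localization and insertion.} For $R\ge1$ define
$$U_i=0,\qquad(U_j,U_k)(t,x)=W\big(t,y;\zeta(t,x_i)\big),\qquad\zeta(t,x_i)=\zeta_0\,\theta\Big(\frac{x_i}{R\lambda_i(t)}\Big).$$
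This field is symmetric and divergence-free, it vanishes for $|x_i|\ge2R\lambda_i$, and $\nabla U(t,0)=\mu E_{jk}$. Since $(\partial_t+a_ix_i\partial_i)\zeta=0$, equation \eqref{2D} shows that $\mathcal E=\PP(\partial_i\zeta\,\partial_\zeta\Pi\,e_i)$. By Step 2,
$$\|\mathcal E\|_{L^2}\le e^{CJ}R^{-\frac12},\qquad\|U\|_{H^{10}}\le e^{CJ}R^{\frac12},\qquad\|\partial_iU\|_{L^\infty}\le e^{CJ}R^{-1},$$
and the weighted norm in $P$ is at most $e^{CJ}R^{5/2}$.

Take $\delta=R^{-3}$ and $R=e^{C'J}$, with $C'$ a large absolute constant. Then $\Lambda\le J$, $P\le e^{CJ}R^{-1/2}$ and $Q\le e^{CJ}R^{1/2}$. Proposition \ref{insert} applies and gives
$$\|\nabla u\|_{L^\infty}+\|\partial_iU\|_{L^\infty}\le e^{CJ}R^{-\frac14}\le\tfrac12e^{-J}.$$
Together with \eqref{up}, this proves \eqref{L1}--\eqref{L3} and the bound on $\mu$. The assertions on $\tilde v^0-v^0=\delta U(0,\cdot/\delta)$ follow from the bound on $\|U\|_{H^{10}}$ and from \eqref{decay}, which shows that $U(0)\in W^{5,1}$.
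\end{proof}

\subsection{Vortex tubes}
Our second tool has a controlled cost in $B^4_{1,1}$. It rests on the computation of the strain induced by a system of tubes parallel to $e_i$ after a linear deformation. The error in the next lemma is uniform in the deformation.

\begin{lem}\label{tube}
Let $b\ge1$ and fix $(i,j,k)$. There is $\chi\in C_c^\infty(\RR^3\setminus\{0\})$, odd in $x_k$ and even in $x_i$ and $x_j$, with $\|\chi\|_{W^{5,1}}\lesssim e^b$ and the following property. For every positive $F=\diag(\lambda_1,\lambda_2,\lambda_3)$ of determinant $1$, the field $Z_F=\PP\big(\lambda_k^{-1}\chi(F^{-1}\cdot)e_k\big)$ satisfies
$$\Big|\nabla Z_F(0)-\lambda_i\,f_b\Big(\log\frac{\lambda_j}{\lambda_k}\Big)E_{jk}\Big|\lesssim e^b .$$
Here $f_b$ is a continuous function such that
\begin{equation}\label{fb}
0\le f_b(w)\le C\min(1,e^w)\ \text{ on }\RR,\qquad f_b\ge c\ \text{ on }[0,b].
\end{equation}
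\end{lem}

\begin{proof}
Fix a smooth even function $g\ge0$, $g\not\equiv0$, supported in $\{1\le|s|\le2\}$. For $\eta\ge0$ and $H=e^\eta$, we first treat
$$\chi_\eta(x)=\theta(x_i)\,g(x_j)\,\frac{x_k}H\,\theta\Big(\frac{x_k}H\Big).$$
Put $G=\lambda_k^{-1}\chi_\eta(F^{-1}\cdot)$, $z=H\lambda_k$ and $\Gamma=(4\pi|x|)^{-1}$. Near the origin $Z_F=\nabla\partial_k\Gamma*G$. So $\nabla Z_F(0)$ is the trace-free diagonal matrix with entries
\begin{equation}\label{entries}
-\int_{\RR^3}\partial_l^2\partial_k\Gamma\;G\,dx,\qquad l=1,2,3.
\end{equation}

We replace the factor $\theta(x_i/\lambda_i)$ of $G$ by $1$. By oddness and homogeneity, $|\partial_l^2\partial_k\Gamma|\lesssim|x_k||x|^{-5}$. With $d=\lambda_i+\lambda_j$, the resulting error is bounded by a constant times
\begin{align*}
\frac{\lambda_j}{\lambda_kz}\int_0^{2z}\!\!\int_{\lambda_i}^\infty\frac{s^2\,dx_i\,ds}{(x_i+\lambda_j+s)^5}
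&\lesssim\frac{\lambda_j}{\lambda_kz}\min\Big(\frac{z^2}{d^3},\frac1d\Big)\\
&\le\min\Big(\frac H{d^2},\frac1{\lambda_k^2}\Big)\le H .
\end{align*}
In the last step we used $\lambda_k^{-1}=\lambda_i\lambda_j\le d^2$.

After this replacement we integrate \eqref{entries} in $x_i$. The entry $l=i$ vanishes, so the other two are opposite. For $l=j$ the kernel becomes
$$\frac1{2\pi}\,\partial_j^2\frac{x_k}{x_j^2+x_k^2}=\frac{x_k(3x_j^2-x_k^2)}{\pi(x_j^2+x_k^2)^3}=\frac1{\pi x_k}\,\partial_k\frac{x_k^3}{(x_j^2+x_k^2)^2}.$$
We integrate by parts in $x_k$ and set $x_j=\lambda_js_1$, $x_k=zs_2$. Since $\lambda_j/\lambda_k=\lambda_i\lambda_j^2$, the entry $l=j$ equals $\lambda_if(\log(\lambda_j/\lambda_k)-\eta)$, where
$$f(w)=\frac1\pi\int_{\RR^2}\frac{g(s_1)\,|s_2^3\theta'(s_2)|}{(e^ws_1^2+e^{-w}s_2^2)^2}\,ds_1ds_2 .$$
On the support of the integrand $1\le|s_1|,|s_2|\le2$, so $ce^{-2|w|}\le f(w)\le Ce^{-2|w|}$. It remains to take $\chi=\int_0^b\chi_\eta\,d\eta$ and $f_b(w)=\int_0^bf(w-\eta)\,d\eta$.
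\end{proof}

We now insert many weak copies of these tubes at widely separated scales.

\begin{prop}\label{chain}
There is an absolute constant $C_1$ with the following property. Let $v$ be admissible. Fix $(i,j,k)$, a sign $\sigma=\pm1$, and numbers $\gamma>0$, $b\ge1$, $S>0$ with $C_1Se^b\le1$. For every sufficiently large integer $n$, with $\tau=S/n$, there are admissible flows $v^{(0)}=v,v^{(1)},\dots,v^{(n)}$ such that, if
$$w^{(m)}=\ell_j^{(m)}-\ell_k^{(m)},\qquad\mu^{(m)}=\tau\sum_{l<m}\lambda_i^{(l)}f_b(w^{(l)}),$$
then for $0\le m\le n$ and $t\in[0,1]$:
\begin{enumerate}
\item $|A^{(m)}-A-\sigma\mu^{(m)}E_{jk}|\le1$ and $0\le\mu^{(m)}\le Cm\tau\lambda_i$;
\item $\|v^{(m)}(0)-v^0\|_{B^4_{1,1}}\lesssim Se^b$, and $\omega^{(m)}(0)=\omega^0$ for $|x|\ge\gamma$;
\item $\|\omega^{(m)}-\omega\|_{L^\infty}+\|v^{(m)}-v\|_{B^{5/2}_{2,1+\gamma}}\le\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
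The constants $M_1,M_2,\dots$ depend on $v,b,S$, but not on $m,n$. We construct the flows by induction, with the bounds
\begin{equation}\label{ind}
\begin{split}
|A^{(m)}-A-\sigma\mu^{(m)}E_{jk}|&\le C_1m\tau e^b,\\
\|\nabla(v^{(m)}-v)\|_{L^\infty}&\le(M_1+1)m\tau .
\end{split}
\end{equation}
The first bound, for the indices up to $m$, gives $|\ell_i^{(l)}-\ell_i|\le1$ for $l\le m$, and hence (1). In particular $F^{(m)}(t)$ stays in a compact set $\mathcal K$ of positive diagonal matrices of determinant $1$, independent of $m$ and $n$. We take $M_1=\sup_{F\in\mathcal K}\|\nabla Z_F\|_{L^\infty}$. Uniformly for $F\in\mathcal K$, the field $Z_F$ is bounded in every Sobolev space, and $\curl Z_F$ is supported in an annulus $\{M_2^{-1}\le|x|\le M_2\}$. Since $\int\chi=0$, we also have $|Z_F|+|x||\nabla Z_F|\le M_2(1+|x|)^{-4}$.

Assume that $v^{(m)}$ has been constructed, and put $Z(t)=Z_{F^{(m)}(t)}$. The operator $\partial_t+A^{(m)}x\cdot\nabla+A^{(m)}$ annihilates $(\lambda_k^{(m)})^{-1}\chi((F^{(m)})^{-1}x)e_k$. It maps gradients to gradients, because $A^{(m)}$ is symmetric. For $U=\sigma\tau Z$ we therefore have $\mathcal E=\tau^2\PP(Z\cdot\nabla Z)$. Choose $\delta_m\in(0,1]$ so small that
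$$\delta_m\|v^{(m)}(0)\|_{H^{10}}\le\tau,\qquad\delta_m^4\|Z(0)\|_{L^1}\le1,\qquad M_2\delta_m<\gamma,$$
and $2M_2^2\delta_m\le\delta_{m-1}$ if $m\ge1$. Then $P\le M_3\tau^2$, $Q\le M_3\tau$ and $\Lambda\le M_3$. For $n$ large, Proposition \ref{insert} produces
$$v^{(m+1)}=v^{(m)}+\delta_m(U+u)(t,\cdot/\delta_m),$$
with $\|\nabla u\|_{L^\infty}\le M_4\tau^{7/4}\le\tau$ and $\|U+u\|_{H^{10}}\le M_4\tau$. With Lemma \ref{tube}, this gives \eqref{ind} for $m+1$ if $C_1$ is large.

Each increment of the datum has $B^4_{1,1}$ norm at most
$$C\tau\big(\|\chi\|_{\dot B^4_{1,1}}+\delta_m^4\|Z(0)\|_{L^1}\big)\lesssim\tau e^b,$$
which proves (2). The rescaled annuli are pairwise disjoint, so
$$\|\omega^{(m)}-\omega\|_{L^\infty}\lesssim M_1\tau+nM_4\tau^{7/4}.$$
Finally,
$$2^{\frac52q}\|\Delta_q(v^{(m+1)}-v^{(m)})\|_{L^2}\lesssim M_4\tau\min\big(2^q\delta_m,(2^q\delta_m)^{-1}\big).$$
The sum of the last factor is $O(1)$ both over $q$ and over $m$. By interpolation between $\ell^1$ and $\ell^\infty$, we get $\|v^{(m)}-v\|_{B^{5/2}_{2,1+\gamma}}\lesssim M_4\tau n^{1/(1+\gamma)}$. Since $\tau=S/n$, property (3) holds for large $n$.
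\end{proof}

\section{Proof of the main results}\label{D}

\subsection{Proof of Theorem \ref{T1}}
Throughout this subsection $N$ is larger than a suitable absolute constant, and
$$K=400,\qquad L=\sqrt N,\qquad X=4KN,\qquad Y=(4K^2-K+1)N .$$
Note that $Y+KN=KX+N$. Replacing $N$ by $KN$ changes $(L,X,Y)$ into $(20L,KX,KY)$.

\begin{defi}
An admissible flow is \emph{of level $N$} if, after a permutation of the coordinates, there are times $0<t_0<t_1<1$ such that
\begin{enumerate}
\item[(a)] $|A|\le e^L$ on $[0,1]$;
\item[(b)] $\ell_2\ge-X/4$ on $[0,t_0]$;
\item[(c)] $|\ell_1-X|\le L$ on $[t_0,t_1]$;
\item[(d)] $|\ell_1|,|\ell_2|,|\ell_3|\le3X$ on $[0,t_1]$;
\item[(e)] $|\ell_3+N|\le L$ on $[t_1,1]$;
\item[(f)] $|\ell_2(1)-Y|\le L$, and $\ell_2(t')\ge\ell_2(t)-L$ whenever $t_1\le t\le t'\le1$.
\end{enumerate}
\end{defi}

The two windows mentioned in the introduction are $[t_0,t_1]$, where $\lambda_1$ is large, and the end of $[t_1,1]$, where $\lambda_2$ is large.

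\subsubsection{The first level}

\begin{prop}\label{base}
For every $\gamma>0$ there is a flow of level $N$ with $v^0\in B^4_{1,1}$ and $\|\omega\|_{L^\infty}\le\gamma$ on $[0,1]$.
\end{prop}

\begin{proof}
Starting from $v=0$, we apply Proposition \ref{layer} four times, with $(i,j,k;D)$ equal successively to
$$(2,1,3;X),\quad(1,3,2;2X),\quad(3,2,1;Y+X-N),\quad(1,2,3;X+N).$$
Each time we take $J$ so large that the right side of \eqref{L3} is at most $\gamma/4$. Let $\mu_1,\dots,\mu_4$ be the four functions $\mu$, and let $D_l(t)=\int_0^t\mu_l$. Up to errors $O(1)$, the final flow has
$$\ell_1=D_1-D_3,\qquad\ell_2=D_3+D_4-D_2,\qquad\ell_3=D_2-D_1-D_4 .$$
By \eqref{nu}, each step multiplies $1+\sup|A|$ by at most $CN$. Hence $|A|\lesssim N^4$ at every stage, which gives (a). Using \eqref{nu} again, we find for large $N$
\begin{align*}
\mu_2(t)>1&\ \Longrightarrow\ D_1(t)\ge X-L/9,\\
\mu_3(t)>1&\ \Longrightarrow\ (D_2-D_1)(t)\ge X-L/9,\\
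\mu_4(t)>1&\ \Longrightarrow\ (D_1-D_3)(t)\ge\max(D_1-D_3)-L/9 .
\end{align*}

Choose $t_0,\bar t,t_1$ with $D_1(t_0)=X-L/2$, $D_3(\bar t)=2$ and $D_3(t_1)=L/2$. There is $t\le\bar t$ with $\mu_3(t)>1$. Then $D_2(t)>1$, so $\mu_2>1$ at some earlier time. Since the $D_l$ are nondecreasing, the first two implications give
\begin{equation}\label{sat}
X-\tfrac19L\le D_1\le X,\qquad2X-\tfrac29L\le D_2\le2X\qquad\text{on }[\bar t,1].
\end{equation}
In particular $0<t_0<\bar t<t_1<1$, and $\max(D_1-D_3)\ge X-L/9-2$.

On $[0,t_0]$ we have $\mu_2\le1$, which gives (b). Considering $[t_0,\bar t]$ and $[\bar t,t_1]$ separately, we get (c). Property (d) holds because $D_3\le L/2$ on $[0,t_1]$. On $[t_1,1]$ we have $D_1-D_3\le X-L/2$, hence $\mu_4\le1$ and $D_4=X+N+O(1)$. With \eqref{sat}, this proves (e) and (f).
\end{proof}

\subsubsection{From one level to the next}
The following proposition is the main step: the level can be multiplied by $K$ at an exponentially small cost.

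\begin{prop}\label{step}
Let $v$ be of level $N$ and let $\gamma>0$. There is a flow $v^*$ of level $KN$ such that
$$\|v^*(0)-v^0\|_{B^4_{1,1}}\le e^{-N/2},\qquad\omega^*(0)=\omega^0\ \text{ for }|x|\ge\gamma,$$
and $\|\omega^*-\omega\|_{L^\infty}+\|v^*-v\|_{B^{5/2}_{2,1+\gamma}}\le2\gamma$ on $[0,1]$.
\end{prop}

\begin{proof}
Let $t_2$ be the first time after $t_1$ at which $\ell_1=0$, and let $t_3$ be the first time at which $\ell_2=Y-5L$. By (d) and (f), $t_1<t_3<1$. Since $\ell_1(t_1)>0>\ell_1(t_3)$, we have $t_1<t_2<t_3$. By (e) and (f), $\ell_1(t')\le\ell_1(t)+3L$ for $t_1\le t\le t'$. Therefore
\begin{gather}
\ell_2\le Y-5L\ \text{ on }[0,t_3],\qquad Y-6L\le\ell_2\le Y+2L\ \text{ on }[t_3,1],\label{g2}\\
\ell_1\le X+4L\ \text{ on }[t_0,t_2],\qquad\ell_1\le3L\ \text{ on }[t_2,t_3].\label{g1}
\end{gather}

We shall use Proposition \ref{chain} twice, with the following \emph{stopping rule}. In the notation of that proposition, put
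$$D^{(m)}(t)=\int_0^t\mu^{(m)}dt',\qquad\Theta^{(m)}=\int_{\{t\,:\,0\le w^{(m)}(t)\le b\}}\lambda_i\,dt .$$
By \eqref{fb}, $c\tau\Theta^{(m)}\le D^{(m+1)}(1)-D^{(m)}(1)\le C\tau\max\lambda_i$. Suppose that
\begin{equation}\label{eff}
\Theta^{(m)}\ge\frac{cN}{m\tau+Se^{-L}}\qquad\text{for }0\le m<n .
\end{equation}
Then
$$D^{(n)}(1)\ge cN\int_0^S\frac{ds}{s+Se^{-L}}\ge cNL .$$
So, given a positive target $\bar D=O(N)$, there is a first $m$ with $D^{(m)}(1)\ge\bar D$. If $n$ is large, then $D^{(m)}(1)\le\bar D+1$ for this $m$. We stop the chain there.

\emph{Step 1: the late window.} We apply Proposition \ref{chain} to $v$ with
$$(i,j,k)=(2,3,1),\qquad\sigma=-1,\qquad b=Y-N,\qquad S=e^{4L-Y},$$
so that $Se^b=e^{4L-N}$. By \eqref{g2} and the bound $\mu^{(m)}\le CS\lambda_2$,
\begin{equation}\label{m1}
\mu^{(m)}\le1\ \text{ on }[0,t_3],\qquad\mu^{(m)}\le Ce^{6L}\ \text{ on }[0,1].
\end{equation}
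On $[t_3,1]$ we have
$$w^{(m)}=\ell_2+2\ell_3-2D^{(m)}+O(1)=Y-2N-2D^{(m)}+O(L).$$
Thus $w^{(m)}(t)\in[0,b]$ whenever $t\ge t_3$ and $D^{(m)}(t)\le N$. If $D^{(m)}(1)\le N$, then (a) gives
$$\Theta^{(m)}\ge\int_{t_3}^1\lambda_2\,dt\ge e^{-L}\big(\lambda_2(1)-\lambda_2(t_3)\big)\ge\tfrac12e^{Y-2L}\ge\frac N{Se^{-L}} .$$
Otherwise $D^{(m)}(\bar t)=N$ for some $\bar t>t_3$, and
$$N-1\le\int_{t_3}^{\bar t}\mu^{(m)}dt\le Cm\tau\,\Theta^{(m)}.$$
So \eqref{eff} holds in both cases. We stop at the target $KY-\ell_1(1)$, which is positive and $O(N)$. Let $\tilde v$ be the resulting flow, and let $\mu_1,D_1$ be the corresponding functions $\mu^{(m)},D^{(m)}$. Then
$$\tilde\ell_1=\ell_1+D_1+O(1),\qquad\tilde\ell_2=\ell_2+O(1),\qquad\tilde\ell_3=\ell_3-D_1+O(1).$$
On $[0,t_3]$ we have $D_1\le1$ and $\tilde A=A+O(1)$.

\emph{Step 2: the early window.} We apply Proposition \ref{chain} to $\tilde v$ with
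$$(i,j,k)=(1,3,2),\qquad\sigma=1,\qquad b=X/2,\qquad S=e^{4L-X},$$
so that $Se^b\le e^{4L-N}$. The upper indices now refer to this second chain. By \eqref{fb} and incompressibility,
$$\lambda_1^{(l)}f_b(w^{(l)})\le C\exp\big(\ell_1^{(l)}+\ell_3^{(l)}-\ell_2^{(l)}\big)=C\exp\big(-2\ell_2^{(l)}\big).$$
Now $\ell_2^{(l)}=\ell_2-D^{(l)}+O(1)$, and $D^{(l)}$ is nondecreasing in $l$. Hence
\begin{equation}\label{cross}
\mu^{(m+1)}\le CS\exp\big(2D^{(m)}-2\ell_2\big)\qquad\text{on }[0,1].
\end{equation}
If $\mu^{(m)}\le1$ on $[0,t_0]$, then (b) and \eqref{cross} give $\mu^{(m+1)}\le Ce^{4L-X/2}\le1$ there. So $\mu^{(m)}\le1$ on $[0,t_0]$ for all $m$. Using (b), (c) and (e), we deduce
\begin{align*}
w^{(m)}(t_0)&=-(\ell_1+2\ell_2)(t_0)+O(1)\le-X/2+O(L)<0,\\
w^{(m)}(t_1)&\ge(\ell_1+2\ell_3)(t_1)-O(1)\ge X-2N-O(L)>b .
\end{align*}
Thus $w^{(m)}$ crosses the whole of $[0,b]$ during $[t_0,t_1]$. On this interval (a) and (c) give
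$$|\partial_tw^{(m)}|\lesssim e^L+m\tau\tilde\lambda_1\lesssim(Se^{-L}+m\tau)\tilde\lambda_1 .$$
Integrating over the crossing, we get $b\lesssim(Se^{-L}+m\tau)\Theta^{(m)}$, which implies \eqref{eff}. We stop at the target $Y+KN$. Let $v^*$ be the resulting flow, and let $\mu_2,D_2$ be the corresponding functions.

We must check that this chain does not act on the part of the path created in Step 1. On $[t_3,1]$, by \eqref{cross} and \eqref{g2},
$$\mu_2\le CSe^{2KN+12L}=Ce^{16L-X/2}\le1 .$$
On $[t_0,t_3]$ we use $\mu_2\le CS\tilde\lambda_1$ and \eqref{g1}. We get $\mu_2\le1$ on $[t_2,t_3]$ and $\mu_2\le Ce^{8L}$ on $[t_0,t_2]$. In summary,
\begin{equation}\label{m2}
\mu_2\le Ce^{8L}\ \text{ on }[0,1],\qquad D_2=Y+KN+O(1)\ \text{ on }[t_2,1].
\end{equation}

\emph{Step 3: the new level.} Up to errors $O(1)$,
$$\ell_1^*=\ell_1+D_1,\qquad\ell_2^*=\ell_2-D_2,\qquad\ell_3^*=\ell_3-D_1+D_2 .$$
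We verify (a)--(f) at level $KN$, with $(\ell_3^*,\ell_1^*,\ell_2^*)$ in place of $(\ell_1,\ell_2,\ell_3)$ and $(t_2,t_3)$ in place of $(t_0,t_1)$.
\begin{enumerate}
\item[(a)] By \eqref{m1} and \eqref{m2}, $|A^*|\le Ce^{8L}\le e^{20L}$.
\item[(b)] On $[0,t_2]$ we have $\ell_1\ge-3X$, so $\ell_1^*\ge-KX/4$.
\item[(c)] On $[t_2,t_3]$ we have $\ell_3^*=\ell_3+N+KX+O(1)$, so $|\ell_3^*-KX|\le2L$.
\item[(d)] On $[0,t_3]$ we have $|\ell_l|\le KX$ for all $l$, $D_1\le1$ and $D_2\le KX+N+1$. Hence $|\ell_l^*|\le3KX$.
\item[(e)] On $[t_3,1]$ we have $\ell_2^*+KN=\ell_2-Y+O(1)$, so $|\ell_2^*+KN|\le7L$.
\item[(f)] The target of Step 1 gives $\ell_1^*(1)=KY+O(1)$. On $[t_3,1]$ the function $D_1$ is nondecreasing, and $\ell_1=-\ell_2-\ell_3$ oscillates by at most $10L$.
\end{enumerate}
The remaining assertions follow from Proposition \ref{chain}, since $Ce^{4L-N}\le e^{-N/2}$.
\end{proof}

\subsubsection{Passage to the limit}
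Put $\gamma_n=2^{-n-3}\varepsilon$. Let $v_0$ be given by Proposition \ref{base} with $\gamma=\varepsilon/2$. Proposition \ref{step}, applied with $\gamma=\gamma_n$ at the $n$th step, produces flows $v_n$ of level $K^nN$. The increments of their data are summable in $B^4_{1,1}\hookrightarrow L^2\cap B^1_{\infty,1}$. By (f), $V_n(1)\to\infty$. Lemma \ref{limit} shows that the solution $v$ with datum $v^0=\lim v_n^0\in B^4_{1,1}$ has $0<T^*\le1$, and then $V(T^*)=\infty$.

Outside any ball centered at the origin, $\omega^0$ coincides with some $\omega_n^0$. So $v^0$ is smooth on $\RR^3\setminus\{0\}$. The vorticities $\omega_n$ converge uniformly on $[0,1]\times\RR^3$ and are bounded by $\varepsilon/2+2\sum\gamma_n=\varepsilon$. The velocities $v_n$ converge in $\mathcal C([0,1];B^{5/2}_{2,r})$ for every $r>1$, since $1+\gamma_n\le r$ for large $n$. By Lemma \ref{limit}, these limits coincide with $\omega$ and $v$ on $[0,T^*)$.

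Finally we replace $v$ by $T^*v(T^*t,x)$. This makes the lifespan equal to $1$ and does not increase the vorticity. Theorem \ref{T1} is proved. \qed

\subsection{Proof of Theorem \ref{T2}}
If $\phi$ is an increasing bijection of $\RR_+$, Fubini's theorem gives
\begin{equation}\label{fub}
\int_1^\infty\frac{\phi(s)}{s^2}\,ds=\int_0^\infty\frac{dy}{\max(1,\phi^{-1}(y))}.
\end{equation}

\subsubsection{The condition is sufficient}
Assume \eqref{osg}. Then $\phi$ is unbounded, so by concavity it is an increasing bijection. After multiplying it by a small constant, we may suppose that it is $\frac12$-Lipschitz. For $v^0\in\mathcal B^\phi$ and any $J\ge0$, Lemma \ref{weight} gives
$$V'(t)=\|\nabla v\|_{L^\infty}\lesssim\|v^0\|_{L^2}+(1+J)\|\omega\|_{L^\infty}+e^{-\phi(J)+CV(t)}\|\omega^0\|_\phi .$$
We take $J=\phi^{-1}(CV(t))$. With $M$ depending only on $v^0$, we obtain
$$\int_0^{V(t)}\frac{dy}{1+\phi^{-1}(Cy)}\le M\int_0^t\big(1+\|\omega\|_{L^\infty}\big)dt' .$$
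If $T^*<\infty$, then $V(t)\to\infty$ as $t\to T^*$, and the left side tends to infinity by \eqref{fub}. Hence the criterion holds.

\subsubsection{The condition is necessary}
Assume that the integral is finite. We replace $\phi(s)$ by $\phi(s)+\sqrt s$, which only strengthens the conclusion. Then $\phi$ is a concave increasing bijection, $\phi^{-1}(y)\le y^2$, and $\phi(s)=o(s)$ at infinity. With $C_0$ from Proposition \ref{layer} and $N_0$ large, we now set
$$K=8C_0,\qquad N_n=K^nN_0,\qquad J_n=\frac{\phi^{-1}(N_n/4)}{12C_0}.$$
Convexity of $\phi^{-1}$ gives $J_{n+1}\ge KJ_n$. The intervals $[N_n/8,N_n/4]$ are disjoint, so by \eqref{fub}
\begin{equation}\label{sum}
\sum_{n\ge0}\frac{N_n}{J_n}\le96\,C_0\int_{N_0/8}^\infty\frac{dy}{\phi^{-1}(y)}\longrightarrow0\qquad\text{as }N_0\to\infty .
\end{equation}
In particular $3C_0N_{n+1}\le J_n\le N_n^2$ for all $n$.

Let $v_0=0$. We obtain $v_{n+1}$ from $v_n$ by Proposition \ref{layer}, with $D=2N_{n+1}$ and $J=J_n$. We take $(i,j,k)=(1,2,3)$ for even $n$ and $(i,j,k)=(2,1,3)$ for odd $n$. We claim that $v_n$ satisfies
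\begin{equation}\label{rec}
\begin{gathered}
V_n(1)\le4C_0N_n,\qquad\|v_n^0\|_{H^{10}}\le e^{J_n},\qquad\|\nabla v_n\|_{L^\infty L^\infty}\le e^{N_n/4},\\
\ell_i(1)\ge N_n\quad\text{if }n\ge1 .
\end{gathered}
\end{equation}
This is clear for $n=0$. If it holds for $v_n$, then Proposition \ref{layer} applies, and $\nu_i\le4e^{N_n/4}$ by \eqref{nu}. For large $N_0$ we get
\begin{align*}
V_{n+1}(1)&\le4C_0N_n+2C_0N_{n+1}+1\le4C_0N_{n+1},\\
\|v^0_{n+1}\|_{H^{10}}&\le e^{J_n}+e^{C_0J_n}\le e^{J_{n+1}},\\
\|\nabla v_{n+1}\|_{L^\infty L^\infty}&\le(1+8C_0N_{n+1})e^{N_n/4}+1\le e^{N_{n+1}/4}.
\end{align*}
By \eqref{L1}, the value of $\ell_j(1)$ for $v_{n+1}$ is at least $-4C_0N_n+2N_{n+1}-1\ge N_{n+1}$. Since $j$ is the index $i$ of the next step, \eqref{rec} is proved.

Let $n\ge1$. By \eqref{nu} and \eqref{rec}, the flow $v_n$ has $\nu_i(0)\le4e^{-3N_n/4}$. So \eqref{L3} at $t=0$ and the $H^{10}$ bound give
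$$\|\Delta_q(\omega^0_{n+1}-\omega^0_n)\|_{L^\infty}\lesssim\min\big(e^{-3N_n/4},\,2^{-q}e^{C_0J_n}\big).$$
For $q\le12C_0J_n$ we have $\phi(q)\le N_n/4$. For larger $q$ we have $\phi(q)\le q/2$, hence $e^{\phi(q)}2^{-q}\le e^{-q/6}$. Therefore
$$\|\omega^0_{n+1}-\omega^0_n\|_\phi\lesssim N_n^2e^{-N_n/2}+e^{-C_0J_n},\qquad\|v^0_{n+1}-v^0_n\|_{L^2}\le e^{-J_n}.$$
The increments of the data are thus summable in $\mathcal B^\phi$, and $V_n(1)\ge N_n\to\infty$. By Lemma \ref{limit}, the limit $v^0\in\mathcal B^\phi$ has lifespan $T^*\le1$, and $\omega_n(t)\to\omega(t)$ as distributions for $t<T^*$. Since $\int_0^1\nu_i\,dt=1$, estimate \eqref{L3} yields
$$\int_0^{T^*}\|\omega\|_{L^\infty}dt\le\sum_{n\ge0}\int_0^1\|\omega_{n+1}-\omega_n\|_{L^\infty}dt\le\sum_{n\ge0}\Big(2C_0K\frac{N_n}{J_n}+e^{-J_n}\Big).$$
By \eqref{sum}, this is at most $\varepsilon$ when $N_0$ is large. The rescaling $T^*v(T^*t,x)$ leaves the integral unchanged and makes the lifespan equal to $1$. This completes the proof of Theorem \ref{T2}. \qed

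\end{document}
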